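\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\sT}{\mathsf T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\SSupp}{\operatorname{SS}}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Non-displaceable Lagrangians]{Every closed symplectic manifold contains a non-displaceable Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
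We prove that every closed symplectic manifold contains a closed embedded Lagrangian submanifold which cannot be displaced by a Hamiltonian isotopy. In dimension at least four, the Lagrangian which we construct is heavy, meets every heavy set, and cannot be displaced by any symplectomorphism. We first find finitely many small tori which are jointly visible to Hamiltonian Floer theory. We then remove their intersection points by a surgery, designed so that the result supports a sheaf close to the direct sum of the tori. Virtual counts enter only through Hamiltonian spectral invariants, so no assumption is made on the symplectic class or on the Chern class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Floer theory was devised to show that certain submanifolds cannot be separated by a Hamiltonian isotopy, and virtual counts have since removed all restrictions on the ambient closed symplectic manifold. In Abouzaid's axiomatic framework \cite{Abo}, for example, a theory of virtual counts produces Hamiltonian Floer complexes and their operations on any such manifold, with a view to local Floer homology and eventually to Fukaya categories.

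The Hamiltonian and Lagrangian theories are nonetheless on an unequal footing. The first never vanishes, because it recovers the homology of the manifold. The second needs a Lagrangian to which it can be applied, and the examples which are available in every symplectic manifold, such as small tori in a Darboux ball, are displaceable. This raises the question of whether Lagrangian intersection rigidity is present in every closed symplectic manifold, or only in special ones. We answer this question, which to our knowledge was open.

\begin{thm} \label{thm:main}
Every closed symplectic manifold $M$ of positive dimension contains a closed, connected, embedded Lagrangian submanifold $L$ such that $\phi(L) \cap L \neq \emptyset$ for every Hamiltonian diffeomorphism $\phi$ of $M$.
\end{thm}

We assume from now on that $M$ is connected, of dimension $2n$. For $n=1$ one can take an equator or a non-contractible simple curve, so we also assume that $n \geq 2$.

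\subsection{Heavy Lagrangians}

Let $c(H)$ denote the spectral invariant of a Hamiltonian $H$ associated to the fundamental class, with rational coefficients, and set $\zeta(H) = \lim_{k \to \infty} c(kH)/k$ if $H$ is autonomous. Following Entov and Polterovich \cite{EP09}, a compact set $X$ is \emph{heavy} if $\zeta(H) \geq \min_X H$ for all such $H$. Our result is more precisely the following.

\begin{thm} \label{thm:heavy}
If $\dim M \geq 4$, the Lagrangian $L$ in Theorem \ref{thm:main} can be chosen to be heavy, and to meet every heavy subset of $M$. In particular, $\psi(L) \cap L \neq \emptyset$ for every symplectomorphism $\psi$ of $M$.
\end{thm}

The last assertion fails for the $2$-torus, and the proof will use the assumption $n \geq 2$ in a very visible way: it requires two disjoint arcs joining interlaced pairs of points on a line.

\begin{rem}
The manifold $L$ is a connected sum of tori and of sphere bundles over the circle. We do not claim that it is orientable, or that its Lagrangian Floer cohomology is defined. Some such freedom is to be expected. For instance, on a $4$-torus or a K3 surface whose symplectic class pairs non-trivially with every non-zero integral class, every oriented Lagrangian is a null-homologous torus.
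\end{rem}

\subsection{Earlier work}

The known constructions of non-displaceable Lagrangians use additional structure on $M$. Important examples are fibres of toric moment maps \cite{EP06,FOOO10} and fixed loci of anti-symplectic involutions, for which the Arnold--Givental conjecture has recently been proved \cite{BSWX}. The results which apply more generally produce singular sets. Entov and Polterovich \cite{EP06} show that every involutive map has a non-displaceable fibre, without control on its geometry. Biran \cite{Bir} discovered the rigidity of the Lagrangian skeleta of polarised K\"ahler manifolds, and Opshtein and Schlenk \cite{OS} constructed further Lagrangian polyhedra of this kind in dimension four. Our contribution is to obtain a smooth embedded submanifold, on an arbitrary $M$.

Several ideas in the proof have antecedents. The principle that finitely many Lagrangians generate all others up to a small error is studied by Ambrosioni, Biran and Cornea \cite{ABC}; Proposition \ref{prop:tori} is a Hamiltonian counterpart. We use Polterovich's surgery \cite{Pol}, its interpretation as a mapping cone, which goes back to Fukaya, Oh, Ohta and Ono, and the related idea that surgery can be traded for a bounding cochain \cite{PW}. The use of torsion sheaves to study displaceability is due to Tamarkin \cite{Tam}. Our locality argument is in the tradition of Chekanov's low-energy Floer theory \cite{Che} and of the barricades of Ganor and Tanny \cite{GT}.

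\subsection{Outline of the proof}

By a \emph{bump} on a compact set, we mean a smooth function with values in $[0,1]$ which equals $1$ near this set. We shall show that $\zeta(-\chi)$ is negative for every bump $\chi$ on $L$. There are two main steps.
\begin{enumerate}
\item We find small Lagrangian tori $T_1, \ldots, T_N$ such that the composition of the flows of any bumps on these tori is larger, in the sense of spectral invariants, than the flow of a positive constant. This is an argument of Lusternik--Schnirelmann type, given in Section \ref{sec:tori}.
\item We construct an embedded Lagrangian $L$ near the union of the tori, such that the flow of any bump on $L$ is larger, up to a small error, than that of some bump on any one of the tori. This occupies Sections \ref{sec:model} and \ref{sec:domination}.
\end{enumerate}
An ordinary surgery does not suffice for the second step, because it replaces the direct sum of two Lagrangians by the cone of a non-zero morphism. We instead replace each intersection point by seven, and perform four surgeries in one direction and three in the other. The two resulting morphisms become null-homotopic at a small cost in action, and we arrange that the two null-homotopies do not interfere with each other.

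\begin{rem}
Both steps are computations on a symplectic torus, the first with generating functions and the second with sheaves. They are transferred to $M$ by Proposition \ref{prop:locality}, which only involves curves of small energy. The role of virtual counts is to provide a subadditive function on the Hamiltonian group of $M$, which assembles these local inequalities into a global obstruction.
\end{rem}

\part{Hamiltonian Floer theory and small tori}

\section{Spectral invariants}
\label{sec:spectral}

\subsection{The input from virtual counts}

Our conventions are that Hamilton's equations are $\dot q = \partial_p H$ and $\dot p = -\partial_q H$, and that the action of a loop is $\int H \, dt - p \, dq$. All coefficients are rational. Let $\cG(M) \cong \widetilde{\Ham}(M) \times \bR$ be the group of time-dependent Hamiltonians, in which we identify those that have the same total integral and generate paths which are homotopic relative to their endpoints. We write $\phi_H$ for the class of $H$, and $\phi_H^a = \phi_{aH}$ if $H$ is autonomous.

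We use the following standard properties of Hamiltonian Floer theory, for which we refer to \cite{Oh,Ush08,Ush10,FOOO19}, and to \cite{Par,Abo} for constructions of the virtual counts. It does not matter which construction is chosen.

\begin{enumerate}
\item[(F1)] The Floer complex of a non-degenerate Hamiltonian is generated by capped orbits, and is filtered by action. The coefficients of the differential and of continuation maps are virtual counts of compactified moduli spaces. Such a count vanishes if the moduli space is empty. It is the usual signed count if the moduli space consists of finitely many regular solutions, without breaking or bubbling.
\item[(F2)] Given a Morse function $f$, there is a constant $\hbar_0 > 0$ with the following property. For all small $\epsilon$, the fundamental class is represented in the Floer complex of $\epsilon f$ by the sum of the local maxima of $f$, with constant cappings, and of generators of action less than $-\hbar_0$. Continuation maps preserve this class.
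\item[(F3)] The infimal action of a representative of this class extends to a function $c = c_M \co \cG(M) \to \bR$, which vanishes at the identity, is invariant under conjugation by symplectomorphisms, and satisfies
\begin{equation}
c(g g') \leq c(g) + c(g'), \qquad c(\phi_H) - c(\phi_{H'}) \leq \int_0^1 \max (H_t - H'_t) \, dt.
\end{equation}
\item[(F4)] The function $c$ is bounded above on the Hamiltonians supported in a given displaceable compact set.
\end{enumerate}
In the language of \cite{Abo}, the last sentence of (F1) is the standard normalisation for a point. We also write $c(H)$ for $c(\phi_H)$.

It is convenient to set $d(g,g') = c(g g'^{-1})$. This function need not be symmetric or positive, but (F3) implies that
\begin{equation} \label{eq:d}
c(g) \leq c(g') + d(g,g'), \qquad d(g_1 g_2, g'_1 g'_2) \leq d(g_1,g'_1) + d(g_2,g'_2),
\end{equation}
and that $d(\phi_H, \phi_{H'}) \leq 0$ whenever $H \leq H'$.

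Let $T^n = \bR^n/\bZ^n$. We shall compare $M$ with the symplectic torus $\bT = T^n \times \bR^n/R\bZ^n$, with coordinates $(q,p)$, where $R$ is chosen large enough for any given compact subset of $T^* T^n$ to embed. The following result is proved in Appendix \ref{sec:locality}.

\begin{prop} \label{prop:locality}
Let $W \subset \bT$ be a compact domain with smooth boundary, a neighbourhood of which is symplectically embedded in $M$. There is a constant $a_0 > 0$ such that every Hamiltonian $G$ which is supported in the interior of $W$, and satisfies $|G| \leq a_0$, also satisfies
\begin{equation}
c_M(G) \leq \max(c_{\bT}(G), 0).
\end{equation}
\end{prop}

We stress that no bound on the derivatives of $G$ is required.

\subsection{Generating functions on the torus}

Call a function $S$ on $\bT$ \emph{admissible} if, for each $t \in [0,1]$, the equations
\begin{equation}
Q = q + t \, \partial_p S(Q,p), \qquad P = p - t \, \partial_Q S(Q,p)
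\end{equation}
define a diffeomorphism $(q,p) \mapsto (Q,P)$. These diffeomorphisms form the Hamiltonian isotopy generated by $S(Q,p)$, considered as a function of $(Q,P)$, and we write $\psi_S \in \cG(\bT)$ for its class. More generally, if $S^s$ is a path of admissible functions, then $\psi_{S^s}$ is generated by $\partial_s S^s(Q,p)$. Every Hamiltonian isotopy which is $C^1$-close to the identity arises in this way. If $h$ is $C^2$-small, and $u$ and $v$ are arbitrary, then $u(p) + h(Q,p) + v(Q)$ is admissible, with class $\phi_v \psi_h \phi_u$.

Given admissible functions $S_0, \ldots, S_m$, we consider the discrete action
\begin{equation} \label{eq:action}
\cA = \sum_{j=0}^m \Big( p_j \cdot (q_j - q_{j+1}) + S_j(q_{j+1}, p_j) \Big), \qquad q_{m+1} = q_0,
\end{equation}
on the quotient of $(\bR^{2n})^{m+1}$ by the diagonal action of the lattice. This quotient is a product $\bT \times V$, where $V$ is the vector space with coordinates
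\begin{equation}
\eta_j = q_j - q_0, \qquad \pi_j = p_j - p_{j-1}, \qquad 1 \leq j \leq m.
\end{equation}
We may use either $(q_0,p_0)$ or $(q_0,p_m)$ as the projection to $\bT$, since they are homotopic. In these coordinates, $\cA$ is the sum of the quadratic form $\eta \cdot \pi$ and of a bounded function with bounded differential.

Let $V \to V_-$ be the projection onto the negative subspace, which has coordinate $\eta - \pi$. The induced map to $\bT \times V_-$ is proper on each sublevel set of $\cA$. Letting $\mu$ be a generator of the top compactly supported cohomology of $\bT \times V_-$, we set
\begin{equation}
c(\cA) = \inf \{ t \mid \mu \textrm{ has non-zero pullback to } H^*_c(\{\cA \leq t\}) \}.
\end{equation}
This is Viterbo's minimax value for the top class \cite{Vit}.

\begin{thm}[\cite{MO,Mil,LZ}] \label{thm:GF}
We have $c(\cA) = c_{\bT}(\psi_{S_m} \cdots \psi_{S_0})$. \qed
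\end{thm}

\begin{rem}
In more detail, $\cA$ is Chaperon's generating family \cite{Cha} for the lift of the graph of the composition to $T^*\bT$, which covers $\overline{\bT} \times \bT$. Its minimax values are the Lagrangian spectral invariants of this lift by \cite{MO,Mil}, and these are the Hamiltonian spectral invariants by \cite{LZ}. There is no ambiguity arising from signs. Two systems of coherent orientations differ by a local system on the space of contractible loops, which is homotopy equivalent to $\bT$, and twisting by a non-trivial one would make the rational Floer homology vanish.
\end{rem}

\section{A jointly visible collection of tori}
\label{sec:tori}

Our goal in this section is to carry out the first step of the outline.

\begin{prop} \label{prop:tori}
There are constants $a, \delta > 0$, and Lagrangian tori $T_1, \ldots, T_N$ in $M$, each contained in a Darboux ball, such that
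\begin{equation} \label{eq:tori}
c(\phi_{h_1}^{-a} \cdots \phi_{h_N}^{-a}) \leq -\delta
\end{equation}
whenever $h_i$ is a bump on $T_i$ for each $i$. We may assume that the tori meet transversely, without triple points, and that their union is connected.
\end{prop}

We begin by fixing some data. Set $m = 2n$. Choose $0 < \rho < 1/10$ so small that a neighbourhood of $W_0 = T^n \times \{|p| \leq 4\rho\}$ embeds symplectically in a Darboux ball in $M$, and regard $W_0$ as a subset of both $M$ and $\bT$. Set $a = a_0/(m+2)$, where $a_0$ is given by Proposition \ref{prop:locality}.

Choose a function $w$ on $T^n$ which equals $\kappa |q|^2/2$ for $|q| \leq 4\rho$, with $\kappa > 0$, and rescale it so that $m \max |dw| < \rho$. Finally, choose a $C^2$-small function $h \geq 0$, not identically zero, which is supported in
\begin{equation}
K = \{ |q| \leq \rho, \ |p| \leq \rho \},
\end{equation}
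and satisfies $h \leq \min(a, \kappa \rho^2/2)$.

Given $\epsilon > 0$, let $P_\epsilon$ be the set of points of $\epsilon \bZ^n$ of norm at most $2\rho$. For a bump $\chi(p)$ on $P_\epsilon$ which is supported in $\{|p| < 3\rho\}$, we write $\chi_j = \chi \circ \phi_w^j$. For $0 \leq j \leq m$, this is a bump on a finite union of disjoint Lagrangian tori, and is supported in the interior of $W_0$.

\begin{lem} \label{lem:LS}
There is a constant $C$, independent of $\epsilon$ and $\chi$, such that for all small $\epsilon$
\begin{equation}
c_M \big( \psi_h \, \phi_{\chi_0}^{-a} \cdots \phi_{\chi_m}^{-a} \big) \leq C \epsilon.
\end{equation}
\end{lem}

\begin{proof}
The product is generated by a Hamiltonian which is supported in $W_0$ and bounded by $a_0$, so it suffices to prove the inequality on $\bT$. There, the product is conjugate to $\phi_w^m \psi_h \phi_\chi^{-a} (\phi_w^{-1} \phi_\chi^{-a})^m$. We thus apply Theorem \ref{thm:GF} with $S_j = -a\chi(p) - w(Q)$ for $j < m$, and $S_m = -a \chi(p) + h(Q,p) + m w(Q)$. Writing $(q,p) = (q_0,p_m)$, we obtain
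\begin{equation}
\cA = \sum_{j=1}^m \big( \eta_j \cdot \pi_j - w(q + \eta_j) + w(q) \big) + h(q,p) - a \sum_{j=0}^m \chi(p_j).
\end{equation}
It suffices to construct a map from the space $\bT \times \bR^{nm}$ of triples $(q,p,\eta)$ to $\{\cA \leq C\epsilon\}$, whose projection to $\bT \times V_-$ is proper of degree $\pm 1$.

Choose a continuous function $\lambda(q,\eta) \geq 0$ which vanishes if $|q| \leq \rho$ and $|\eta| \leq \rho$, and which equals $\kappa + \max |D^2 w|$ if $|q| \geq 2\rho$ or $|\eta| \geq 2\rho$. As a first approximation to the desired map, we set
\begin{equation} \label{eq:cycle}
\pi_j = dw(q) - \lambda(q,\eta) \eta_j.
\end{equation}
This has the required degree. Moreover, the first sum in $\cA$ is at most $-\kappa |\eta|^2/2$ along it. Indeed, this follows from the explicit form of $w$ if $|q|$ and $|\eta|$ are at most $2\rho$, and from Taylor's formula otherwise.

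On the set where $(q,p) \in K$ and $|\eta| \leq \rho$, Equation \eqref{eq:cycle} gives $p_j = p - (m-j) \kappa q$. This is a map from the $2n$-dimensional space $K$ to $(\bR^n)^{m+1}$. Equip the target with the cubical structure whose vertex set is $(\epsilon \bZ^n)^{m+1}$. By cellular approximation, we can move the map by a distance $O(\epsilon)$ into the $2n$-skeleton. Since $m + 1 > 2n$, at least one of the components $p_j$ of each point of this skeleton lies in $\epsilon \bZ^n$. For points in the image of our map, this component lies in $P_\epsilon$, because $m\kappa < 1/4$.

Extend this displacement of the coordinates $p_j$ to all $(q,p,\eta)$, so that it has size $O(\epsilon)$ and vanishes for $|\eta| \geq 2\rho$. This does not affect the degree, and changes the terms of $\cA$ other than the last sum by $O(\epsilon)$. It remains to observe that the term $h(q,p)$ is always compensated. If $(q,p) \notin K$, it vanishes. If $|\eta| \geq \rho$, it is at most $\kappa |\eta|^2/2$. In the remaining case, one of the numbers $\chi(p_j)$ equals $1$, and $h \leq a$.
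\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tori}]
The isotopy $\psi_h$ is generated by a non-negative Hamiltonian, which is positive at all times at a maximum of $h$. This Hamiltonian is therefore bounded below by an autonomous function $h' \geq 0$ which is not identically zero, and Lemma \ref{lem:LS} gives
\begin{equation} \label{eq:local-tori}
d \big( \phi_{\chi_0}^{-a} \cdots \phi_{\chi_m}^{-a}, \, \phi_{h'}^{-1} \big) \leq C \epsilon.
\end{equation}

Choose images $h'_1, \ldots, h'_r$ of $h'$ under Hamiltonian diffeomorphisms of $M$, so that the sets $\{h'_i > 0\}$ cover $M$. The flow of $h'_i$ fixes each point of its zero set. The Hamiltonian
\begin{equation}
h'_1 + h'_2 \circ \phi_{h'_1}^{-t} + h'_3 \circ \phi_{h'_2}^{-t} \circ \phi_{h'_1}^{-t} + \cdots
\end{equation}
which generates the product of these flows is thus everywhere positive; let $3\delta$ be its minimum. It follows that $c(\phi_{h'_r}^{-1} \cdots \phi_{h'_1}^{-1}) \leq -3\delta$.

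Now fix $\epsilon$ so that $rC\epsilon \leq \delta$, and let $T_1, \ldots, T_N$ be the images of the tori $\phi_w^{-j}(T^n \times \{p\})$, for $0 \leq j \leq m$ and $p \in P_\epsilon$, under these $r$ diffeomorphisms. If $\chi$ is a sum of disjointly supported bumps on the points of $P_\epsilon$, each $\phi_{\chi_j}^{-a}$ is a product of flows of bumps on the individual tori. By shrinking the support of $\chi$, we can make these bumps smaller than any prescribed ones. Multiplying the $r$ conjugates of Equation \eqref{eq:local-tori}, and using Equation \eqref{eq:d}, we obtain Equation \eqref{eq:tori} with right hand side $-2\delta$, for the corresponding ordering of the tori.

Adjoining further tori only decreases the left hand side, so we may use a chain of small tori to make the union robustly connected. Moving $T_i$ by a Hamiltonian isotopy $\psi$ has the effect of conjugating the corresponding factor, which changes the left hand side by at most $c(\psi) + c(\psi^{-1})$. We can thus put the tori in general position at a total cost of at most $\delta$.
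\end{proof}

\part{Removing the intersection points}

\section{The local model}
\label{sec:model}

\subsection{Sheaves carried by a Lagrangian}

We use the microlocal theory of sheaves of $\bQ$-vector spaces \cite{KS}, in the unbounded derived category. The estimates which we quote are stated for bounded complexes. They rest on the non-characteristic deformation lemma, which holds without this assumption by \cite{RS}; see \cite{GV} for their use in this generality.

For a manifold $X$, let $\cT(X)$ be Tamarkin's category \cite{Tam,GS}. It consists of the complexes on $X \times \bR$ for which the map $\bQ_{[0,\infty)} \to \bQ_{\{0\}}$ induces an isomorphism by convolution in the variable $t \in \bR$. This condition is local on $X$, and is preserved by sums and cones. Writing $\sT_b$ for translation by $b$ in the variable $t$, there are natural morphisms $\tau_b \co F \to \sT_b F$ for $b \geq 0$, which are compatible with addition of the parameter.

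The basic objects are the constant sheaves $\cE_f = \bQ_{\{t \geq f(x)\}}$ on epigraphs. If $f \leq g$, there is a restriction map $\cE_f \to \cE_g$, with kernel $\cE_{f,g} = \bQ_{\{f \leq t < g\}}$, and $\tau_b$ is a special case of it. For arbitrary $f$ and $g$, we have
\begin{equation} \label{eq:hom}
\Hom(\cE_f, \cE_g[k]) = H^k(X, \{g < f\}),
\end{equation}
because the left hand side is the cohomology of $\{t \geq g\}$ relative to $\{g \leq t < f\}$. Composition with restriction maps corresponds to restriction of relative cohomology classes.

\begin{defin}
Let $\Lambda \subset T^*X$ be a closed subset which is proper over $X$. A complex $F$ on $X \times \bR$ is \emph{carried by} $\Lambda$ if, away from the zero section, $\SSupp(F)$ consists of covectors $\tau(p + dt)$ with $p \in \Lambda$ and $\tau > 0$.
\end{defin}

This condition is also local on $X$, and is preserved by translations, sums and cones. If $f$ is of class $C^1$, then $\cE_f$ is carried by the graph $\Lambda_f$ of $-df$. By a \emph{shear}, we mean pullback under $(x,t) \mapsto (x, t - g(x))$ for a smooth function $g$. It takes $\cE_f$ to $\cE_{f+g}$, and translates carrying sets by $-dg$.

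For the next statement, let $\varphi \co Z \times \bR^k \to X$ be a submersion, and let $\cA$ be a function on $Z \times \bR^k$. Define $\sigma(z,y,t) = (\varphi(z,y), t - \cA(z,y))$, and let $\pi$ be the projection which forgets $y \in \bR^k$.

\begin{lem} \label{lem:push}
Let $F$ be carried by $\Lambda$, and let $\Lambda'$ be the set of covectors $(p_z,p_y) = \varphi^* \xi - d\cA$ with $\xi \in \Lambda$. Assume that, on $\Lambda'$ and locally uniformly in $z$, we have $|p_y| \to \infty$ as $|y| \to \infty$, and $|p_z| \leq C(1 + |p_y|)$. Then $\pi_! \sigma^{-1} F$ is carried by the set of points $(z,p_z)$ for which $(z,y,p_z,0) \in \Lambda'$ for some $y$.
\end{lem}

\begin{proof}
The complex $\sigma^{-1}F$ is carried by $\Lambda'$ by \cite[Proposition 5.4.5]{KS}. By \cite[Theorem 1.16]{GS}, each point of the microsupport of its direct image is a limit of covectors $\tau_i (p_{z,i} + dt)$, arising from points of $\Lambda'$ for which $\tau_i p_{y,i} \to 0$. If $\tau_i \to 0$, the second assumption shows that the limit lies in the zero section. Otherwise $p_{y,i} \to 0$, and the first assumption allows us to pass to a subsequence along which $y_i$ converges.
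\end{proof}

\subsection{Modifications}

For $F \in \cT(X)$, we consider the sum of all its translates and shifts:
\begin{equation}
\langle F \rangle = \bigoplus_{b \in \bR, \, k \in \bZ} \sT_b F[k].
\end{equation}
It is carried by the same sets as $F$.

\begin{defin}
An object $K$ of $\cT(X)$ is \emph{small} if it has compact support in $X \times \bR$, and is carried by a compact set. We say that $F'$ is a \emph{modification} of $F$ along $K$ if there is a morphism between $F$ and $F'$, in either direction, whose cone is $\langle K \rangle$.
\end{defin}

Modifications can be performed locally, in the following sense. Suppose that the restriction of $F$ to an open set $U \subset X$ is a direct sum $E \oplus E''$, and that $E'$ is a modification of $E$ along a small object $K$ of $\cT(U)$. Then $E'$ is either the cone of a morphism $\langle K \rangle \to E$, or the fibre of a morphism $E \to \langle K \rangle$. The two extensions of $\langle K \rangle$ to $X$, by zero and by direct image, agree. By adjunction, this morphism extends to one between $\langle K \rangle$ and $F$. We obtain a modification of $F$ along $K$ which restricts to $E' \oplus E''$ over $U$, and is unchanged away from the projection of the support of $K$.

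We shall reduce local statements to the case of a positive definite form. Write $x = (x',x'') \in \bR^{n-k} \times \bR^k$, and set $Q_k = |x'|^2 - |x''|^2$. Define $\Phi F = \pi_! \sigma^{-1} F$, where
\begin{equation}
\sigma(x,y,t) = \big(x', y, t + \tfrac12 |x'' - y|^2 \big).
\end{equation}
Let $\ell$ be the linear symplectomorphism $(x',x'',p',p'') \mapsto (x', x'' + p'', p', p'')$.

\begin{lem} \label{lem:Phi}
The functor $\Phi$ is an autoequivalence of $\cT(\bR^n)$ which commutes with sums and translations, and satisfies $\Phi \cE_0 \cong \cE_0[-k]$ and $\Phi \cE_{Q_0} \cong \cE_{Q_k}$. If $F$ is carried by a set $\Lambda$ which, outside a compact set, is contained in $\Lambda_0 \cup \Lambda_{Q_0}$, then $\Phi F$ is carried by $\ell(\Lambda)$. Moreover, $\Phi$ preserves small objects.
\end{lem}

\begin{proof}
The functor is a composition of two shears with the Fourier transform in the variable $x''$, which is an equivalence by \cite[Theorem 3.5]{Tam}. The set $\{y \mid t + \frac12 |x''-y|^2 \geq 0\}$ is $\bR^k$ if $t \geq 0$, and otherwise has no compactly supported cohomology; this computes $\Phi \cE_0$. The identity
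\begin{equation}
|y|^2 - \tfrac12 |x'' - y|^2 = \tfrac12 |y + x''|^2 - |x''|^2
\end{equation}
exhibits $\Phi \cE_{Q_0}$ as the direct image of a constant sheaf under a proper map to $\{t \geq Q_k\}$ whose fibres are balls.

Next, we apply Lemma \ref{lem:push}. A point $(x',y,\xi',\xi'')$ of $\Lambda$ gives rise to the covector with $p_x = (\xi', x''-y)$ and $p_y = \xi'' - (x'' - y)$. For large $y$, we have $\xi'' = 0$ or $\xi'' = -2y$, so the assumptions hold, and the resulting set is $\ell(\Lambda)$.

Finally, if $K$ is small, the support of $\Phi K$ is proper over $\bR^n$. Over the complement of a large ball, $\Phi K$ is carried by the empty set, so it is locally constant, and hence vanishes.
\end{proof}

\subsection{A single surgery}

If $Q$ is a non-degenerate quadratic form of index $k$, Equation \eqref{eq:hom} shows that $\Hom(\cE_0, \cE_Q[k])$ has rank one, both over $\bR^n$ and over a ball centred at the origin.

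\begin{lem} \label{lem:surgery}
Let $E$ be the fibre of a non-zero morphism $\cE_0 \to \cE_Q[k]$. Two modifications, along objects supported arbitrarily close to the origin, turn $\langle E \rangle$ into a complex which is carried by an embedded Lagrangian. This Lagrangian is obtained from $\Lambda_0 \cup \Lambda_Q$ by a surgery in an arbitrarily small neighbourhood of the intersection point.
\end{lem}

\begin{proof}
The dilation $(x,t) \mapsto (\lambda x, \lambda^2 t)$ preserves $E$, so we may ignore the size of the supports. By Lemma \ref{lem:Phi}, we may assume that $Q = |x|^2$, in which case $E = \cE_{0,Q}$.

Choose a radial function $g$, with $0 \leq g \leq Q$, which vanishes for $|x| \leq 1$, equals $(|x|-1)^{3/2}$ when $|x|$ is slightly larger than $1$, and equals $Q$ for $|x| \geq 2$. We require that it be smooth, without critical points, for $|x| > 1$. Set $g_\pm = (Q \pm g)/2$. The natural morphisms
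\begin{equation}
\cE_{0,Q} \longrightarrow \cE_{g_-,Q} \longleftarrow \cE_{g_-,g_+}
\end{equation}
have cones $\cE_{0,g_-}[1]$ and $\cE_{g_+,Q}$, which are small. The last sheaf is carried by
\begin{equation}
\{ (x, -x \pm \tfrac12 dg) \mid |x| \geq 1 \}.
\end{equation}
The two sheets are disjoint for $|x| > 1$, and are joined along the unit sphere by a smooth fold. This set is therefore an embedded Lagrangian $S^{n-1} \times \bR$, which agrees with $\Lambda_0 \cup \Lambda_Q$ for $|x| \geq 2$.
\end{proof}

\subsection{Seven surgeries}

We now come to the key construction. Note that, in contrast with the previous result, it starts from the direct sum of the two sheets.

\begin{prop} \label{prop:seven}
Let $Q$ be a non-degenerate quadratic form on $\bR^n$, with $n \geq 2$. A finite sequence of modifications turns $\langle \cE_0 \oplus \cE_Q \rangle$ into a complex which is carried by a connected embedded Lagrangian. This Lagrangian agrees with $\Lambda_0 \cup \Lambda_Q$ outside a compact set, and is obtained from two Lagrangian planes by seven surgeries.
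\end{prop}

\begin{proof}
By Lemma \ref{lem:Phi}, we may assume that $Q = |x|^2$.

\smallskip\noindent{\bf Step 1:} We introduce seven intersection points. Let $e \geq 0$ be a Morse function on $\bR$ which equals $x_1^2$ outside a compact set, and whose critical points are four minima of value $0$, separated by three maxima of value $1$. Set
\begin{equation}
f(x) = |x|^2 + \beta(x_2, \ldots, x_n) \big( e(x_1) - x_1^2 \big),
\end{equation}
where $\beta$ is a compactly supported bump on the ball of radius $2$, with sufficiently small gradient. The function $f$ agrees with $Q$ outside a compact set. Its critical points lie on the first axis, and consist of four minima $m_1, \ldots, m_4$ of value $0$, separated by three saddles of index $1$ and value $1$. The set $\{f < 1\}$ has four components $B_i \ni m_i$, and the closures of consecutive components meet at a saddle.

Since $n \geq 2$, we can join $m_1$ to $m_3$ by an arc which passes above the axis, and $m_2$ to $m_4$ by an arc which passes below it. We choose these arcs, and open neighbourhoods $U_{13}$ and $U_{24}$ of them, so that the open sets
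\begin{equation}
O = B_1 \cup B_3 \cup U_{13} \quad \textrm{and} \quad O' = B_2 \cup B_4 \cup U_{24}
\end{equation}
are disjoint. In particular, $U = U_{13} \cup U_{24}$ contains no saddle. Choose smooth functions $f_1$ and $f_2$ with the following properties:
\begin{enumerate}
\item $f_1 \leq f$, with equality outside a compact subset of $U$, and $f_1 \leq 0$ on the two arcs;
\item $f_2 \geq \max(1, f, Q)$, and $f_2 = Q$ outside a compact set.
\end{enumerate}
The restriction map $\cE_Q \to \cE_{f_2}$ has small kernel. Since $\langle \cE_0 \rangle \cong \langle \cE_1 \rangle$, this modifies $\langle \cE_0 \oplus \cE_Q \rangle$ to $\langle \cE_1 \oplus \cE_{f_2} \rangle$.

\smallskip\noindent{\bf Step 2:} We join the two sheets at the saddles. The set $\{f_1 < 1\}$ is contained in $O \cup O'$, so the indicator function of $O$ is locally constant on it. Its coboundary is a class
\begin{equation}
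v \in H^1(\bR^n, \{f_1 < 1\}) = \Hom(\cE_1, \cE_{f_1}[1]).
\end{equation}
Let $G$ be the fibre of $v$. The composition of $v$ with the restriction map to $\cE_{f_2}[1]$ lies in $H^1(\bR^n) = 0$. The octahedral axiom thus gives a morphism $G \to \cE_1 \oplus \cE_{f_2}$ with cone $\cE_{f_1,f_2}[1]$, so that $\langle G \rangle$ is a modification of the outcome of Step 1.

Each saddle lies between a component contained in $O$ and one contained in $O'$. The class $v$ is therefore non-zero on every small ball around a saddle. On the other hand, it vanishes over $U$, because the indicator function is locally constant on all of $U$.

\smallskip\noindent{\bf Step 3:} We join the two sheets at the minima, working over $U$. The vanishing of $v$ implies that
\begin{equation} \label{eq:split}
\langle G \rangle|_U \cong \langle \cE_1 \oplus \cE_{f_1} \rangle \cong \langle \cE_0[n-1] \oplus \cE_{f_1} \rangle.
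\end{equation}
The group $\Hom(\cE_f, \cE_0[n])$ over $U$ is $H^n(U, U \setminus \{m_1, \ldots, m_4\})$, which has a basis given by the local orientation classes $[m_i]$. Consider the morphism
\begin{equation}
u = [m_1] + [m_2] - [m_3] - [m_4],
\end{equation}
and let $E$ be its fibre. The class $u$ vanishes relative to the complement of the two arcs, and hence relative to $\{f_1 > 0\}$. In other words, the composition of $\cE_{f_1} \to \cE_f$ with $u$ is zero. The octahedral axiom gives a morphism $\cE_0[n-1] \oplus \cE_{f_1} \to E$ with cone $\cE_{f_1,f}[1]$, which is a small object over $U$.

By Equation \eqref{eq:split}, we can therefore modify $\langle G \rangle$ to a complex $F$ which agrees with $\langle E \rangle$ over $U$, and with $\langle G \rangle$ away from the support of $f - f_1$. Both descriptions show that $F$ is carried by $\Lambda_0 \cup \Lambda_f$.

\smallskip\noindent{\bf Step 4:} The intersection points of $\Lambda_0$ and $\Lambda_f$ lie over the seven critical points of $f$. Consider a Morse chart at each of them. At a saddle, $F$ is the sum of the translates and shifts of the fibre of a non-zero morphism $\cE_1 \to \cE_f[1]$. At a minimum, it is the sum of those of the fibre of a non-zero morphism $\cE_f \to \cE_0[n]$. Up to a shear, these are the cases $k=1$ and $k=n$ of Lemma \ref{lem:surgery}. Applying this Lemma in each of the seven charts removes all the intersection points.
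\end{proof}

\begin{rem}
Following the morphism $u$ and then the morphism $v$, one returns to the original sheet with a different action and a different degree. This is why we must take the sum of all translates and shifts. It also explains why there is no conflict with the rigidity of exact Lagrangians: the Lagrangian which we obtain is not exact, and has non-zero Maslov class.
\end{rem}

\section{From sheaves to spectral invariants}
\label{sec:domination}

Let $\theta_1, \ldots, \theta_N$ be closed $1$-forms on $T^n$ whose graphs $\Gamma_i$ meet transversely, without triple points, at points lying over distinct points of $T^n$. Assume that the union of the graphs is connected, and let $W \subset T^*T^n$ be a compact neighbourhood of it. For each $i$, translation by $-\theta_i$ defines a symplectic embedding $\iota_i \co W \to \bT$ which takes $\Gamma_i$ to $\{p=0\}$.

\begin{prop} \label{prop:dominate}
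For each $\epsilon > 0$, there is a closed, connected, embedded Lagrangian $L$ in the interior of $W$ with the following property. For each $i$, and each bump $\chi$ on $L$ supported in the interior of $W$, there is a bump $h$ on $\Gamma_i$, also supported there, such that
\begin{equation}
c_{\bT}(\phi_\chi^{-b} \phi_h^{b}) \leq \epsilon \quad \textrm{for all } b > 0.
\end{equation}
Here both functions are transported to $\bT$ by $\iota_i$.
\end{prop}

\subsection{Construction of the Lagrangian}

Let $F_j$ be the object of $\cT(T^n)$ which is locally given by $\langle \cE_g \rangle$, for $g$ a primitive of $-\theta_j$. It is well-defined because it is locally a sum over all such primitives, and it is carried by $\Gamma_j$. Set $F = \bigoplus_j F_j$.

Consider a point of $\Gamma_j \cap \Gamma_k$. In a Morse chart for the difference of two primitives, the summand $F_j \oplus F_k$ is a shear of $\langle \cE_0 \oplus \cE_Q \rangle$, for a non-degenerate quadratic form $Q$. We perform the modifications of Proposition \ref{prop:seven} on this summand, after applying to them the dilation $(x,t) \mapsto (\lambda x, \lambda^2 t)$.

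For small $\lambda$, these modifications take place inside the chart. They change the carrying set only in a small neighbourhood of the intersection point, which lies in $W$ and is disjoint from the other graphs. Doing this at every intersection point, we obtain a complex $F'$ carried by a closed, connected, embedded Lagrangian $L \subset W$.

Call \emph{height} of a small object the length of the shortest interval containing the projection of its support to the $t$-axis. The number of modifications is independent of $\lambda$, and each takes place along an object of height $O(\lambda)$. We fix $\lambda$ so that the sum of these heights is less than $\epsilon$.

The construction is compatible with shears. If we replace every form $\theta_j$ by $\theta_j - \theta_i$, it produces the translate of $L$ by $-\theta_i$, and we may assume that the bound on heights holds for each $i$. For the rest of the proof we may thus assume that $\theta_i = 0$, so that
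\begin{equation} \label{eq:summand}
\cE_0 \textrm{ is a direct summand of } F.
\end{equation}

\subsection{Proof of Proposition \ref{prop:dominate}}

Choose $\eta > 0$ so that $\chi$ equals $1$ on all translates of $L$ in the $p$-direction by vectors of norm at most $\eta$, and so that $\{|p| \leq \eta\}$ lies in the interior of $W$. Let $h = h(p)$ be a bump on the zero section which is supported in this set.

Fix $b > 0$, and an open interval $I \supset [0,b]$ which is bounded. For $m$ large, there are admissible functions $S^s$, for $s \in I$, with $S^0 = 0$ and $\psi_{S^s} = \phi_\chi^{-s/m}$. Consider the family of discrete actions
\begin{equation}
\cA_s = \sum_{j=0}^m p_j \cdot (q_j - q_{j+1}) + s \, h(p_0) + \sum_{j=1}^m S^s(q_{j+1}, p_j)
\end{equation}
on $\bT \times V$. By Theorem \ref{thm:GF}, we have $c(\cA_0) = 0$, and our task is to show that $c(\cA_b) \leq \epsilon$.

We insert a sheaf into this functional at the point $q_1$. For $t \in \bR$, let $\sigma_t(s,z) = (q_1, t - \cA_s(z))$, and define for each object $E$ of $\cT(T^n)$
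\begin{equation}
\Theta_t(E) = H^*_c \big( [0,b) \times \bT \times V ; \, \sigma_t^{-1} E \big).
\end{equation}
This is a cohomological functor, and $\tau_r$ induces natural maps $\Theta_t(E) \to \Theta_{t-r}(E)$.

\begin{lem} \label{lem:vanish}
If $E$ is carried by $L$, then $\Theta_t(E) = 0$ for all $t$.
\end{lem}

\begin{proof}
Pull back $E$ to $I \times \bT \times V \times \bR$ by the maps $\sigma_t$, and let $E'$ be the direct image with compact supports on $I \times \bR$. Lemma \ref{lem:push} applies to the direct image along $V$, because $L$ is compact and $\cA_s$ differs from a non-degenerate quadratic form by a function with bounded differential. The direct image along $\bT$ is proper \cite[Proposition 5.4.4]{KS}. We conclude that $E'$ is carried by the set of covectors $-\partial_s \cA_s(z) \, ds$, where $z$ satisfies
\begin{equation} \label{eq:critical}
d_z \cA_s = \xi \cdot dq_1 \quad \textrm{for some } (q_1, \xi) \in L.
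\end{equation}

The component of Equation \eqref{eq:critical} along $q_1$ asserts that $p_1 = p_0 + \xi$. The components along $p_j$ and $q_{j+1}$, for $1 \leq j \leq m$, assert that the points $(q_j,p_j)$ are successive images of $(q_1,p_1)$ under $\phi_\chi^{-s/m}$. Since $\partial_s S^s(Q,p) = -\chi(Q,P)/m$, and $\chi$ is preserved by its own flow, we find that
\begin{equation}
-\partial_s \cA_s(z) = \chi(q_1, p_0 + \xi) - h(p_0).
\end{equation}
This number is non-negative, because the first term equals $1$ whenever the second is non-zero.

The microsupport of $E'$ thus consists of covectors whose $ds$-component is non-negative. The same holds for its restriction to each line $I \times \{t\}$ by \cite[Corollary 6.4.4]{KS}. By the microlocal Morse lemma \cite[Proposition 5.4.17]{KS}, the cohomology of such a complex on $[0,b]$ restricts isomorphically to its stalk at $b$. Its compactly supported cohomology on $[0,b)$, which is $\Theta_t(E)$, therefore vanishes.
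\end{proof}

Say that $E$ is \emph{$r$-negligible} if the map $\Theta_t(E) \to \Theta_{t-r}(E)$ vanishes for all $t$. This property passes to direct summands. If two terms of an exact triangle are respectively $r$-negligible and $r'$-negligible, the long exact sequence shows that the third is $(r+r')$-negligible.

If $K$ is a small object of height less than $r$, then $K$ and $\sT_r K$ have disjoint supports. The morphism $\tau_r$ then vanishes on $K$, and hence on $\langle K \rangle$, so that $\langle K \rangle$ is $r$-negligible. Since $F'$ is $0$-negligible by Lemma \ref{lem:vanish}, it follows that $F$ is $\epsilon$-negligible. By Equation \eqref{eq:summand}, so is $\cE_0$.

To interpret this, let $X_t$ be the set of points $(s,z) \in [0,b] \times \bT \times V$ for which $\cA_s(z) \leq t$. We have an exact sequence
\begin{equation}
\Theta_t(\cE_0) \longrightarrow H^*_c(X_t) \longrightarrow H^*_c(\{\cA_b \leq t\}),
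\end{equation}
which is compatible with restriction to smaller values of $t$. The projection from $X_t$ to $\bT \times V_-$ is proper, so $\mu$ defines a class in the middle group. If $t < c(\cA_b)$, this class comes from $\Theta_t(\cE_0)$. It therefore vanishes on $X_{t-\epsilon}$, and in particular on $\{\cA_0 \leq t - \epsilon\}$. This implies that $t - \epsilon \leq c(\cA_0) = 0$, and completes the proof of Proposition \ref{prop:dominate}. \qed

\section{Proof of the main theorems}

Let $T_1, \ldots, T_N$, $a$ and $\delta$ be given by Proposition \ref{prop:tori}. In order to apply the previous section, we need to recognise these tori as graphs.

\begin{lem} \label{lem:plumbing}
There are closed $1$-forms $\theta_1, \ldots, \theta_N$ as in Section \ref{sec:domination}, and a symplectomorphism from a neighbourhood of $\bigcup T_i \subset M$ to a neighbourhood of $\bigcup \Gamma_i \subset T^*T^n$, which takes $T_i$ to $\Gamma_i$.
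\end{lem}

\begin{proof}
Orient the tori. They are null-homologous, so each pair has equally many positive and negative intersection points. We begin by realising the same intersection pattern by graphs.

Start with constant forms $\xi_1, \ldots, \xi_N$, no three of which are collinear. To create two points of $\Gamma_i \cap \Gamma_j$, choose a small ball in $T^n$, with linear coordinates in which $\xi_j - \xi_i = dx_1$, and add to $\xi_i$ the differential of
\begin{equation}
g(x) = \lambda \, g_1(x_1/\lambda) \, g_2(x_2, \ldots, x_n).
\end{equation}
Here $g_1$ and $g_2$ are non-negative and compactly supported. We require that $g'_1$ take the value $1$ exactly twice, transversely, and that the only critical point of $g_2$ with positive value be a non-degenerate maximum of value $1$. The equation $dg = dx_1$ then has exactly two solutions, and they are non-degenerate of opposite signs. For small $\lambda$, the form $dg$ remains close to the line spanned by $dx_1$, so no intersections with other graphs are created. Repeating this construction in disjoint balls produces the desired forms.

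Match the intersection points of the two configurations according to their labels and signs. Near each of them, there is a symplectomorphism which identifies the two pairs of branches. Because the signs agree, it can be chosen to preserve the orientations of both branches. The resulting germs then extend to diffeomorphisms $T_i \to \Gamma_i$. Weinstein's neighbourhood theorem, applied relative to a neighbourhood of the intersection points, gives the result.
\end{proof}

Let $W$ be a compact neighbourhood of the tori, with smooth boundary, which lies inside the domain of this symplectomorphism. Choose $a_0$ so that Proposition \ref{prop:locality} applies to each of the $N$ embeddings $\iota_i \co W \to \bT$, and choose an integer $k$ so that $b = a/k \leq a_0$. Finally, let $L \subset W \subset M$ be given by Proposition \ref{prop:dominate}, with
\begin{equation}
\epsilon = \frac{\delta}{2Nk}.
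\end{equation}

\begin{prop} \label{prop:estimate}
Every bump $\chi$ on $L$ satisfies $\zeta(-\chi) \leq -\delta/(2Na)$.
\end{prop}

\begin{proof}
By monotonicity, we may assume that $\chi$ is supported in the interior of $W$. Let $h_i$ be the bump on $T_i$ provided by Proposition \ref{prop:dominate}. The element $\phi_\chi^{-b} \phi_{h_i}^b$ is generated by the Hamiltonian $b(h_i \circ \phi_\chi^{bt} - \chi)$, which is supported in the interior of $W$, and is bounded by $b$. Proposition \ref{prop:locality} thus implies that $d(\phi_\chi^{-b}, \phi_{h_i}^{-b}) \leq \epsilon$ on $M$.

Applying Equation \eqref{eq:d} to $k$ copies of each of these $N$ inequalities, we obtain
\begin{equation}
c(\phi_\chi^{-Na}) \leq c(\phi_{h_1}^{-a} \cdots \phi_{h_N}^{-a}) + Nk\epsilon \leq -\delta/2.
\end{equation}
The result follows from the subadditivity of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
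If $L$ were displaceable, there would be a bump $\chi$ on $L$ with displaceable support. By (F4), the numbers $c(s\chi)$ would be bounded above for $s > 0$. On the other hand, $c(s\chi) \geq -c(-s\chi)$ by (F3), and the right hand side tends to infinity by Proposition \ref{prop:estimate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heavy}]
If $X$ is a compact set disjoint from $L$, we can choose a bump $\chi$ on $L$ which vanishes on $X$. Since $\zeta(-\chi) < 0$, the set $X$ is not heavy. Thus $L$ meets every heavy set.

To show that $L$ is itself heavy, we use a theorem of Mak, Sun and Varolgunes \cite{MSV}: the union of two Poisson commuting compact sets, neither of which is heavy, is not heavy. Let $\chi$ be a bump on $L$ having $1/2$ as a regular value. The sets $\{\chi \leq 1/2\}$ and $\{\chi \geq 1/2\}$ Poisson commute, and their union $M$ is heavy. The first is not heavy, so the second is. Hence $L$ has arbitrarily small heavy neighbourhoods, which implies that it is heavy.

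Finally, heaviness is preserved by symplectomorphisms, so $\psi(L)$ is heavy, and meets $L$.
\end{proof}

\appendix

\section{Locality at small energy}
\label{sec:locality}

We now prove Proposition \ref{prop:locality}. Let $W^+$ be the union of $W$ with a closed collar, contained in both $M$ and $\bT$. Choose compatible almost complex structures $J$, and Morse--Smale functions $f$, on these two manifolds, which agree near $W^+$. We require that $W = \{f \geq 0\}$ and $W^+ = \{f \geq -4\}$, and that $f$ have no critical value in $[-4,0]$.

We consider Floer and continuation equations for Hamiltonians which equal $\epsilon f$ outside a compact subset of the interior of $W$. In this region, the equation is
\begin{equation} \label{eq:floer}
\partial_s u + J \partial_t u + \epsilon \nabla f = 0.
\end{equation}
For small $\epsilon$, the orbits which do not lie in $W$ are critical points of $f$. The energy of a solution is $\int |\partial_s u|^2$, and the action decreases as $s$ increases along a Floer trajectory.

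\begin{lem} \label{lem:confine}
There is a constant $\hbar > 0$, independent of the Hamiltonians in $W$, such that the following holds for small $\epsilon$, in both $M$ and $\bT$, for every solution of energy at most $\hbar$.
\begin{enumerate}
\item If its positive end lies in $W$, it is contained in $W^+$.
\item Otherwise, it is homotopic relative to its ends to the concatenation of a cylinder in $W^+$ (which may be absent) with a path of constant loops.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $r > 0$ which is smaller than the injectivity radius and than half the distance from $W$ to $\{f \leq -1\}$, and such that $f$ varies by less than $1/4$ on sets of diameter $r$. We first claim that every loop $u(s_0, \cdot)$ which meets $\{f \leq -1\}$ has diameter less than $r$.

Rescale the metric on the cylinder so that it has circumference $\gamma$. Away from $W$, the graph of $u$ is pseudo-holomorphic for an almost complex structure on the product, which is close to the split one if $\epsilon$ is small compared to $\gamma$. If the claim fails, the loop contains at least $r/(4\gamma)$ points which are at mutual distance at least $\gamma$, and at distance at least $r$ from $W$. The balls of radius $\gamma/4$ around the corresponding points of the graph are disjoint. By the monotonicity inequality \cite{Sik}, each contains an area of at least $c_0 \gamma^2$, with $c_0$ independent of $\gamma$.

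These balls lie over the region $|s - s_0| \leq 1$. By Equation \eqref{eq:floer}, the part of the graph over this region which lies outside $W$ has area at most $C(\hbar + \epsilon^2 + \gamma^2)$. This is a contradiction if $\gamma$ is small and $\hbar \leq \gamma^2$, which proves the claim.

Next, we show that if $u(s_0, \cdot)$ meets $\{f < -3\}$, no later loop meets $\{f \geq -2\}$. Otherwise, let $s_1$ be the first time at which this happens. By the claim, the average $\bar f(s) = \int f(u(s,t)) \, dt$ increases by at least $1/2$ between $s_0$ and $s_1$, and Equation \eqref{eq:floer} holds on this interval. The isoperimetric inequality for short loops bounds the integral of the $1$-form $df \circ J$ by a constant multiple of the square of the length. We therefore have
\begin{equation}
\bar f'(s) \leq C \int |\partial_t u|^2 \, dt - \epsilon \int |\nabla f|^2 \, dt \leq 2C \int |\partial_s u|^2 \, dt,
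\end{equation}
provided that $2C\epsilon \leq 1$. This is a contradiction if $2C\hbar < 1/2$.

The first assertion follows at once. For the second, we have shown that the loops lie in $W^+$ until one of them meets $\{f < -3\}$, and that all of them have diameter less than $r$ from then on.
\end{proof}

We decrease $\hbar$ so that it is smaller than the area of every non-constant holomorphic sphere, and than the constant $\hbar_0$ in (F2), and we set $a_0 = \hbar/20$.

\begin{proof}[Proof of Proposition \ref{prop:locality}]
Set $b = \max(c_{\bT}(G), 0) \leq a_0$, and fix $0 < \eta < a_0$. Choose $\epsilon$ so small that $\epsilon |f| < \eta/2$, and let $G'$ be a non-degenerate perturbation of $G + \epsilon f$, supported in the interior of $W$, with $|G' - G| < \eta$. Choose a homotopy from $\epsilon f$ to $G'$ which is close to the linear one, and is constant outside $W$. We use the same data on $W^+$ in both manifolds.

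For generic choices, all Floer trajectories and continuation solutions in $W^+$ are regular \cite{FHS}; for the Hamiltonian $\epsilon f$, we use the fact that they are gradient lines when $\epsilon$ is small. We write $\kappa$ for the continuation map, and $e$ for the representative of the fundamental class given by (F2), with subscripts indicating the manifold.

Call a generator \emph{interior} if it is an orbit in $W$ equipped with a capping in $W^+$. Since $\bT$ is aspherical, the symplectic form and the Chern class vanish on $\pi_2(W^+)$. The interior generators of the two theories are thus identified, and have the same actions and indices.

On $\bT$, we can write
\begin{equation}
\kappa_{\bT}(e_{\bT}) - \partial y = z,
\end{equation}
where the action of $z$ is less than $b + \eta$. The chains $z$ and $\kappa_{\bT}(e_{\bT})$ have action at most $3a_0$. The boundary depth of $G'$ is at most its oscillation \cite{Ush13}, so we may choose $y$ to have action at most $8a_0$. Let $y'$ be the sum of the terms of $y$ on interior generators, and consider the cycle
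\begin{equation}
z_M = \kappa_M(e_M) - \partial y'
\end{equation}
on $M$. It represents the fundamental class, and we claim that its action is at most $b + \eta$.

Let $x$ be a generator of action greater than $b + \eta$. The terms of $e_M$ of action less than $-\hbar_0$ cannot contribute to its coefficient in $z_M$. The other contributions come from (possibly broken) solutions of energy less than $\hbar$, without bubbles, which start at an interior generator or at a maximum of $f$ with its constant capping. Lemma \ref{lem:confine} applies to each of their components.

If $x$ is an orbit outside $W$, the existence of such a solution implies that its capping has zero area. Its action would then be less than $\eta$, so there is no such solution. If $x$ is an orbit in $W$, all these solutions lie in $W^+$, and their existence implies that $x$ is interior.

In this last case, the relevant moduli spaces consist of regular unbroken solutions, so by (F1) the coefficient of $x$ in $z_M$ is their signed count. Applying Lemma \ref{lem:confine} to $\bT$, we see that exactly the same solutions compute the coefficient of $x$ in $\kappa_{\bT}(e_{\bT}) - \partial y = z$. This coefficient vanishes, which proves the claim.

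We conclude that $c_M(G) \leq c_M(G') + \eta \leq b + 2\eta$, and the result follows because $\eta$ is arbitrary.
\end{proof}

\end{document}
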